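\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}
\setlist[itemize]{leftmargin=*}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\mg}{\mathfrak{m}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
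\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title{Isaacs equations without the Cordes condition:\\ viscosity solutions with nonintegrable Hessians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $H^2$ theory underlying Galerkin methods for Isaacs equations with Cordes coefficients does not extend to general uniformly elliptic equations, even for constant coefficients and polynomial data. For every $\delta>0$, we construct in dimension six a smooth uniformly elliptic operator $F$ and a viscosity solution of $F(\nabla^2u)=0$ such that $|\nabla^2u|^\delta$ is not locally integrable. In particular, viscosity solutions need not belong to $W^{2,1}_{\rm loc}$. The singular set has Hausdorff codimension at most $\delta$. In dimension nine, the equation can be chosen as an Isaacs equation with compact control sets and no source term. These solutions cannot be approximated with order higher than $3/2+\delta$ by piecewise polynomials of any fixed degree, on any sequence of shape-regular meshes.
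\end{abstract}

\section{Introduction}

This work addresses the question of whether solutions of uniformly elliptic, fully nonlinear equations have integrable second derivatives. The answer determines how far numerical methods based on strong solutions can reach.

Under the Cordes condition, Hamilton--Jacobi--Bellman and Isaacs equations on convex domains are well-posed in $H^2$. This has led to discontinuous Galerkin and interior penalty methods of arbitrary order~\cite{smears,kawecki}, and to the $H^2$-conforming virtual element methods of Bonnet, Cangiani, Dedner, and Nochetto~\cite{bonnet}, which are our starting point; see~\cite{sprekeler} for a $W^{2,p}$ version of the framework. In dimension three and higher, the Cordes condition is stronger than uniform ellipticity, and one would like to remove it. Minimal residual methods~\cite{gallistl} do so when a strong solution is known to exist. Monotone schemes~\cite{souganidis,salgado} need only a viscosity solution, but are of low order.

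For a uniformly elliptic equation $F(\nabla^2u)=0$ in dimension $d$, with $F$ neither convex nor concave, the general regularity theory gives the following. Viscosity solutions are of class $C^{1,\varepsilon}$~\cite{cabre}, and their pointwise Hessians are locally in $L^\varepsilon$~\cite{lin,cabre}. If $DF$ is uniformly continuous, they are classical outside a closed set of Hausdorff dimension at most $d-\varepsilon$~\cite{ass}. In each statement, $\varepsilon>0$ is small and depends on $d$ and on the ellipticity ratio.

In the opposite direction, Nadirashvili and Vl\u{a}du\c{t} found nonclassical solutions~\cite{nv07}, and then solutions with unbounded Hessians~\cite{nv08}, down to dimension five~\cite{nv13}; see also~\cite{ntv}. These examples are homogeneous of degree larger than one and smooth away from the origin. Even after dummy variables are added, they belong to $W^{2,5}_{\rm loc}$ and their singular sets have codimension at least five. To our knowledge, it has been open in every dimension $d\ge3$ whether all viscosity solutions belong to $H^2_{\rm loc}$, or even to $W^{2,1}_{\rm loc}$.

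Our results are the following.
\begin{itemize}
\item {\bf Failure of Sobolev regularity.} In every dimension $d\ge6$, there is no exponent $\delta>0$ such that the Hessians of all solutions are locally in $L^\delta$. This holds for smooth operators.
\item {\bf Large singular sets.} The singular set can have dimension arbitrarily close to $d$. The codimension in the theorem of Armstrong, Silvestre, and Smart~\cite{ass} therefore tends to zero as the ellipticity ratio grows.
\item {\bf Isaacs equations.} In dimension nine, the example satisfies the assumptions of~\cite{bonnet} on the domain and the data, with uniform ellipticity in place of the Cordes condition. No scheme can both be stable in $H^2$ and converge to its viscosity solution.
\item {\bf An order barrier.} Neither high polynomial degree nor shape-regular adaptive refinement can give an order above $3/2+\delta$ for these solutions. In higher dimensions, the barrier comes arbitrarily close to one.
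\end{itemize}
The ellipticity ratios in our examples are large, and the dimensions three, four, and five are not covered.

As in~\cite{nv07}, we first build a function whose Hessians have uniformly indefinite differences, and then fit an operator to it. The function is a sum of oscillations at finer and finer scales, in the spirit of convex integration~\cite{nash,gromov}. Counterexamples for \emph{linear} equations with measurable coefficients include those of~\cite{safonov,nadirashvili}. We also recall a 2026 preprint of Le, Sun, and Tran on the failure of $W^{1,1}$ estimates for such equations in dimension three, which we mention from memory and do not use. In the linear setting the Hessian is constrained at each point separately. Here every \emph{pair} of points gives a constraint.

The mechanism can be described as follows. For large $\nu$, the Hessian of the function $\re(\nu\,\xi_2\xi_1^2+\nu^2\xi_3\xi_2^2)$ on $\mathbb C^3$ is traceless and varies quickly in every direction. This remains true in the stretched variable $\xi_0=L\xi_3$ as long as $L\ll\nu^2$. One may therefore add a lattice of bumps of unit size, and differences of Hessians stay indefinite. If each bump contains a copy of $\re(\xi_1\xi_0^2)$, the initial configuration reappears, with permuted variables, on a fraction of the volume that does not depend on $\nu$. Three such steps divide amplitudes by $\nu^3$ and lengths by almost $\nu^2$, so they multiply the Hessian by almost $\nu$.

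Section~\ref{sec:model} contains the precise statements. In section~\ref{sec:framework} we list the properties required of the bump, and in section~\ref{sec:construction} we use them to build the solution. Section~\ref{sec:analysis} is devoted to the proofs of ellipticity and irregularity. In section~\ref{sec:variants} we show that the operator can be taken smooth, or of Isaacs form. Section~\ref{sec:realization} provides explicit bumps and the order barrier.

\section{The continuous problem}\label{sec:model}

We write $\cS_d$ for the symmetric $d\times d$ matrices, with Frobenius product $A:M$ and norm $|M|$. A function $F\colon\cS_d\to\RR$ is \emph{uniformly elliptic} if there is $\mu\ge1$ such that $\mu^{-1}\tr N\le F(M+N)-F(M)\le\mu\tr N$ whenever $N\ge0$. We consider
\begin{equation}\label{eq:pde}
F(\nabla^2u)=0\quad\text{in }\Omega:=(-1,1)^d.
\end{equation}
A continuous function $u$ is a \emph{viscosity solution} if, for $\varphi\in C^2$, one has $F(\nabla^2\varphi)\ge0$ at strict local maxima of $u-\varphi$ and $F(\nabla^2\varphi)\le0$ at strict local minima. A viscosity solution in $C(\overline\Omega)$ is determined by its boundary values~\cite[Chapter~5]{cabre}. A particular case of~\eqref{eq:pde} is the Isaacs equation
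\begin{equation}\label{eq:isaacs}
\inf_{\alpha\in\Lambda_1}\sup_{\beta\in\Lambda_2}A^{\alpha,\beta}:\nabla^2u=0\quad\text{in }\Omega,
\end{equation}
where $\Lambda_1$, $\Lambda_2$ are compact metric spaces and the matrices $A^{\alpha,\beta}$ are positive definite, continuous in $(\alpha,\beta)$, and independent of $x$.

We call a polytopal mesh of $\Omega$ \emph{$\sigma$-regular} if each of its elements $K$ is star-shaped with respect to a ball of radius $\sigma\diam K$. No quasi-uniformity is required.

\begin{theorem}[main result]\label{thm:main}
Let $k\in\{2,3\}$, let $r\ge3$ be an integer, and let $d=kr$ and $\delta\in(0,1)$. There exist a uniformly elliptic $F\in C^\infty(\cS_d)$, whose derivatives of each positive order are bounded, a compact null set $\Sigma\subset\Omega$, and a viscosity solution $u\in C^1(\overline\Omega)\cap C^\infty(\Omega\setminus\Sigma)$ of~\eqref{eq:pde}, equal to a cubic polynomial near $\partial\Omega$, with the following properties.
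\begin{enumerate}[label=\rm(\roman*)]
\item $\int_{\omega\setminus\Sigma}|\nabla^2u|^\delta\,dx=\infty$ for every open set $\omega\subset\Omega$ that meets $\Sigma$.
\item The Hausdorff dimension of $\Sigma$ is at least $d-\delta$.
\item For all $m\in\mathbb N$ and $\sigma>0$ there is $c>0$ such that every piecewise polynomial $v$ of degree at most $m$, on any $\sigma$-regular mesh with $N$ elements, satisfies
\[
\|u-v\|_{L^1(\Omega)}\ge c\,h^{\frac r{r-1}+\delta},\qquad h:=N^{-1/d}.
\]
\item If $k=3$, then $u$ is also a viscosity solution of an equation of the form~\eqref{eq:isaacs}.
\end{enumerate}
\end{theorem}

\begin{corollary}[no strong solution]
In dimension nine, there are an equation~\eqref{eq:isaacs} and cubic Dirichlet data for which no function in $C(\overline\Omega)\cap W^{2,d}_{\rm loc}(\Omega)$ solves the problem almost everywhere. The viscosity solution $u$ is not in $W^{2,1}_{\rm loc}(\Omega)$, and any sequence $u_h\in W^{2,1}(\Omega)$ converging to $u$ in $L^1(\Omega)$ satisfies $\|\nabla^2u_h\|_{L^1(\Omega)}\to\infty$.
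\end{corollary}

\begin{proof}
By~(i), the distributional Hessian of $u$ is not a finite measure on any neighborhood of $\Sigma$. This gives the second sentence, by lower semicontinuity of the total variation. The first follows from uniqueness, since $W^{2,d}_{\rm loc}$ solutions are viscosity solutions~\cite{lions}.
\end{proof}

\begin{remark}[other dimensions]
One may add variables on which $u$ does not depend, and add their Laplacian to the operator. This gives (i) and (ii) in every dimension $d\ge6$, and (iv) in every dimension $d\ge9$. The singular set then reaches the boundary.
\end{remark}

We measure how indefinite a symmetric matrix is by its \emph{margin}
\[
\mg(M):=\min\Big\{\max_{|v|=1}v\cdot Mv,\ \max_{|v|=1}(-v\cdot Mv)\Big\}.
\]
The margin is even, positively homogeneous, and $1$-Lipschitz. It is at least the margin of any principal submatrix. If $M$ is traceless and of size at most $d$, then $\mg(M)\ge d^{-3/2}|M|$. The next statement is a form of the ellipticity criterion used in~\cite{nv07,ntv}.

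\begin{proposition}[fitting an operator]\label{prop:fit}
Let $\cH\subset\cS_d$ be nonempty, let $c>0$, and assume that
\begin{equation}\label{eq:criterion}
\mg(M-M')\ge c|M-M'|\quad\text{for all }M,M'\in\cH.
\end{equation}
Let $\mu:=2d/c$, $\cE:=\{A\in\cS_d\mid I\le A\le\mu I\}$, and $\cP(M):=\max_{A\in\cE}A:M$, where we may assume $c\le1$. Then $F_0(M):=\inf_{M'\in\cH}\cP(M-M')$ is uniformly elliptic, vanishes on $\cH$, and satisfies $DF_0\in\cE$ almost everywhere.
\end{proposition}

\begin{proof}
One has $\cP(M)=\mu\tr M_+-\tr M_-\ge\mu\,\mg(M)-d|M|$, so that
\begin{equation}\label{eq:pucci}
\mg(M)\ge c|M|\quad\Longrightarrow\quad\cP(M)\ge d|M|.
\end{equation}
Hence $F_0=0$ on $\cH$. The functions $\cP(\cdot-M')$ are uniformly Lipschitz, so $F_0$ is finite. Their increments in a direction $N\ge0$ lie between $\tr N$ and $\mu\tr N$, and this property passes to the infimum.
\end{proof}

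\section{Framework}\label{sec:framework}

We fix $k$, $r$, and $d=kr$ as in Theorem~\ref{thm:main}, and an exponent $\gamma$ such that
\begin{equation}\label{eq:gamma}
\frac r{r-1}<\gamma<2.
\end{equation}
The physical variable $x\in\RR^d$ is split into $r$ blocks $x_i\in\RR^k$, whose index is understood modulo $r$. The reference variable is $\xi=(\xi_0,\dots,\xi_{r-1})$, with $\xi_s\in\RR^k$. Matrices are split accordingly into $k\times k$ blocks $M_{i,i'}$.

The construction depends on a \emph{profile} $\psi\in C_c^\infty(\RR^d)$ and on a compact convex neighborhood $B$ of the origin, called the \emph{plateau}. We only use the three assumptions below, which are verified in section~\ref{sec:realization}.

\begin{assumption}[polynomial plateau]\label{as:plateau}
On $B$, the profile coincides with
\[
p(\xi):=\tfrac12\,\xi_0\cdot(E+Q(\xi_1))\xi_0+\xi_0\cdot G\xi_1.
\]
Here $G\in\RR^{k\times k}$, the matrix $E\in\cS_k$ is traceless, and $Q$ is an injective linear map from $\RR^k$ to the traceless matrices of $\cS_k$. The linear map $R\colon\RR^k\to\RR^{k\times k}$ given by $R(z)w:=Q(w)z$ is injective, and $E+Q(\xi_1)\ne0$ for $\xi\in B$.
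\end{assumption}

Up to symmetry, the only nonzero blocks of $\nabla^2p$ are thus
\begin{equation}\label{eq:hessp}
(\nabla^2p)_{0,0}=E+Q(\xi_1),\qquad(\nabla^2p)_{0,1}=G+R(\xi_0).
\end{equation}

\begin{assumption}[extremality]\label{as:extremal}
There are positive semidefinite $A^\pm\in\cS_d$ such that $B$ is exactly the set of maximum points of $A^+:\nabla^2\psi$, and exactly the set of minimum points of $A^-:\nabla^2\psi$. The blocks $A^\pm_{s,s'}$ vanish unless $s,s'\in\{0,1\}$, and the blocks $A^\pm_{1,1}$ are multiples of the identity.
\end{assumption}

\begin{assumption}[nested boxes]\label{as:boxes}
There is $\rho\in(0,1/3)$ such that the box
\[
U:=\{\xi\mid|\xi_s|_\infty<\rho^s\text{ for }0\le s<r\}
\]
satisfies $3\rho U\subset B\subset\supp\psi\subset U$.
\end{assumption}

The Isaacs form of the operator will require in addition that
\begin{equation}\label{eq:indep}
E\notin Q(\RR^k).
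\end{equation}

The ratio between consecutive scales is a parameter $\lambda$, and all statements below hold for $\lambda$ large enough. The constants hidden in $\lesssim$, $\gtrsim$, $\simeq$, and $O(\cdot)$ depend only on the data of this section, and never on $\lambda$. We write $o(1)$ for quantities that tend to zero as $\lambda\to\infty$, uniformly in all other variables, including the generation $j$.

\section{The construction}\label{sec:construction}

Generation $j$ will have length scale $\lambda^{-j}$, amplitude $\lambda^{-\gamma j}$, and Hessians of size $S_j$, where
\[
S_j:=\lambda^{(2-\gamma)j},\qquad\theta:=S_{-r},\qquad\kappa:=1-\theta\lambda^{-r},\qquad\tau:=\kappa/(1-\theta).
\]
Note that $\theta=o(1)$ and $\kappa,\tau=1+o(1)$. We introduce the linear maps
\[
L_jx:=(\lambda^{j-s}x_{j-s})_{0\le s<r},\qquad J\xi:=(\lambda^r\xi_{r-1},\xi_0,\dots,\xi_{r-2}),
\]
which satisfy $L_j=JL_{j-1}$. For $M\in\cS_d$, let $[M]_j$ be the matrix with blocks
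\[
([M]_j)_{s,s'}:=S_j^{-1}\lambda^{s+s'}M_{j-s,j-s'},\qquad0\le s,s'<r.
\]
If $\varphi(x)=\lambda^{-\gamma j}f(L_jx)$, then $[\nabla^2\varphi(x)]_j=\nabla^2f(L_jx)$. Up to a permutation, $S_j[M]_j$ is congruent to $M$ through a diagonal matrix with entries in $[1,\lambda^{r-1}]$. Therefore
\begin{equation}\label{eq:transfer}
|M|\le S_j|[M]_j|,\qquad\mg(M)\ge\lambda^{2-2r}S_j\,\mg([M]_j)\quad\text{if }\mg([M]_j)\ge0.
\end{equation}

The bumps are placed along a finite lattice:
\[
\cN:=\{(n_0,0,\dots,0)\mid n_0\in2\ZZ^k,\ |n_0|_\infty+1\le(\lambda\rho)^r\},\qquad\Psi:=\sum_{n\in\cN}\psi(\cdot-n).
\]
The boxes $U+n$ are disjoint, so each derivative of $\Psi$ is $O(1)$. Moreover,
\begin{equation}\label{eq:lattice}
\#\cN\simeq\lambda^d,\qquad J^{-1}(U+\cN)\subset\rho U.
\end{equation}

\subsection{The sets of Hessians}

For $j\in\ZZ$, let $\cA_j$ be the affine space of matrices $H\in\cS_d$ whose only nonzero blocks are, up to symmetry,
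\begin{equation}\label{eq:form}
H_{i,i}=S_i(\tau E+Q(w_i)),\qquad H_{i,i-1}=\lambda^{-1}S_i(\tau G+R(z_i)),\qquad j-r<i\le j,
\end{equation}
for some $z_i,w_i\in\RR^k$. Since $r\ge3$ and $Q$, $R$ are injective, the $z_i,w_i$ are affine coordinates on $\cA_j$. Their index is an integer, and is not reduced modulo $r$. Let $\cA_j^0$ be the subset where $|z_i|_\infty,|w_i|_\infty\le2$ for all $i$.

We define $Y_j$ on $\cA_j$, and $\Xi_j$ and $X_j$ on $\cA_{j-1}$, by
\begin{gather}
Y_j(H):=(z_j,w_j,w_{j-1},\dots,w_{j-r+2}),\notag\\
\Xi_j(H):=JY_{j-1}(H)=(\lambda^rw_{j-r+1},z_{j-1},w_{j-1},\dots,w_{j-r+2}),\label{eq:Xi}\\
[X_j(H)]_j:=[H]_j+\kappa\nabla^2\Psi(\Xi_j(H)).\label{eq:X}
\end{gather}
The map $\Xi_j$ reads a position from a Hessian, and $X_j$ adds the Hessian of the bump at this position.

\begin{lemma}[one step]\label{lem:step}
Let $H\in\cA^0_{j-1}$ and $n\in\cN$, and assume that $\xi:=\Xi_j(H)-n\in B$. Then $X_j(H)\in\cA_j^0$. Its coordinates of index $j-r<i<j$ are those of $H$, and
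\begin{equation}\label{eq:update}
z_j=\theta z_{j-r}+\kappa\xi_0,\qquad w_j=\theta w_{j-r}+\kappa\xi_1.
\end{equation}
In particular, $Y_j(X_j(H))=\xi+o(1)$.
\end{lemma}

\begin{proof}
By~\eqref{eq:hessp}, the map $X_j$ adds $\kappa S_j(E+Q(\xi_1))$ to the block $(j,j)$ and $\kappa\lambda^{-1}S_j(G+R(\xi_0))$ to the block $(j,j-1)$. These are the blocks of $H$ with $i=j-r$ in~\eqref{eq:form}. Formula~\eqref{eq:update} follows from $S_{j-r}=\theta S_j$ and $\theta\tau+\kappa=\tau$. The other claims follow from~\eqref{eq:update}, \eqref{eq:Xi}, and $B\subset U$.
\end{proof}

We distinguish the Hessians that will be modified again from those that are final:
\begin{align*}
\cB_j&:=\{X_j(H)\mid H\in\cA^0_{j-1},\ \Xi_j(H)\in B+\cN\}\subset\cA_j^0,\\
\cH_j&:=\{X_j(H)\mid H\in\cB_{j-1},\ \Xi_j(H)\notin B+\cN\},\qquad\cH:=\bigcup_{j\ge1}\cH_j.
\end{align*}
All definitions depend on $j$ only through $S_j$ and the class of $j$ modulo $r$. Hence
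\begin{equation}\label{eq:selfsimilar}
X_{j+r}(S_rH)=S_rX_j(H),\qquad\cH_{j+r}=S_r\cH_j.
\end{equation}

\subsection{The solution}

\begin{proposition}[generations]\label{prop:generations}
There are $u_j\in C^\infty(\RR^d)$ and compact sets $C_j$, $j\ge0$, with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item $C_j$ is a disjoint union of $(\#\cN)^j$ \emph{cells} $a+L_j^{-1}B$.
\item On each cell, $\nabla^2u_j\in\cB_j$, and its coordinates are such that $z_i-\lambda^ix_i$ and $w_i-\lambda^{i-1}x_{i-1}$ are constant. The constant $e:=Y_j(\nabla^2u_j(x))-L_j(x-a)$ belongs to $\rho U$.
\item For $j\ge1$, the \emph{boxes} $a+L_j^{-1}U$ are disjoint, each cell of $C_{j-1}$ contains $\#\cN$ of them in its interior, and
\begin{equation}\label{eq:uj}
u_j=u_{j-1}+\kappa\lambda^{-\gamma j}\sum_a\psi(L_j(\cdot-a)).
\end{equation}
Moreover, $\nabla^2u_j\in\cH_j$ on $C_{j-1}\setminus C_j$.
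\end{enumerate}
\end{proposition}

\begin{proof}
Let $p_\tau(\xi_0,\xi_1)$ be the polynomial $p$ with $E,G$ replaced by $\tau E,\tau G$, and set
\[
C_0:=L_0^{-1}B,\qquad u_0(x):=\sum_{-r<i\le0}\lambda^{-\gamma i}p_\tau(\lambda^ix_i,\lambda^{i-1}x_{i-1}).
\]
Then $\nabla^2u_0(x)$ is the element of $\cA_0$ with $z_i=\lambda^ix_i$ and $w_i=\lambda^{i-1}x_{i-1}$, so $e=0$. For $x\in C_0$, the same formulas with $-r\le i\le-1$ define $H\in\cA^0_{-1}$ such that $\Xi_0(H)=L_0x\in B$. Since $\theta\lambda^{-r}+\kappa=1$, Lemma~\ref{lem:step} gives $\nabla^2u_0(x)=X_0(H)\in\cB_0$.

Assume that generation $j-1$ has been built. For each of its cells, with data $(a',e')$, and each $n\in\cN$, define $a$ by the identity
\[
L_j(x-a)=J\big(L_{j-1}(x-a')+e'\big)-n.
\]
On that cell, the right-hand side equals $\Xi_j(\nabla^2u_{j-1}(x))-n$. The corresponding boxes are disjoint. By~\eqref{eq:lattice}, their points satisfy $L_{j-1}(x-a')\in\rho U-e'\subset2\rho U$, so they lie in the interior of the cell.

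Define $C_j$ by (a) and $u_j$ by~\eqref{eq:uj}. On $C_{j-1}$ one has $\nabla^2u_j=X_j(\nabla^2u_{j-1})$, and a point $x\in C_{j-1}$ belongs to $C_j$ exactly when $\Xi_j(\nabla^2u_{j-1}(x))\in B+\cN$. This proves (a) and (c). Property (b) follows from Lemma~\ref{lem:step}, using again that $\theta\lambda^{-r}+\kappa=1$.
\end{proof}

By (b), $u_j$ is a cubic polynomial on each cell of $C_j$. Since $\gamma>1$, the differences $u_j-u_{j-1}$ are summable in $C^1$, and we let
\[
u:=\lim_{j\to\infty}u_j,\qquad\Sigma:=\bigcap_jC_j,\qquad\Omega_0:=L_0^{-1}(2\rho U)\subset C_0.
\]
One has $u=u_j$ outside $C_j$. Thus $u$ is smooth outside $\Sigma$, and $\nabla^2u\in\cH$ in $\Omega_0\setminus\Sigma$. The boxes of the first generation lie in $L_0^{-1}(\rho U)$, so $u=u_0$ near $\partial\Omega_0$.

\section{Analysis of the construction}\label{sec:analysis}

Our goal is to prove that $\cH$ satisfies~\eqref{eq:criterion} (Theorem~\ref{thm:elliptic}) and that $\nabla^2u$ is not integrable (Theorem~\ref{thm:irregular}). With section~\ref{subsec:isaacs} in mind, we estimate $M-tM'$ rather than $M-M'$. We call $t$ \emph{admissible} if $t=1$, or if~\eqref{eq:indep} holds and $t_0^{-1}\le t\le t_0$. The constant $t_0\in(1,2]$ does not depend on $\lambda$, and is fixed in the proof of Lemma~\ref{lem:separation}.

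\begin{lemma}[sizes]\label{lem:size}
If $H\in\cB_j$, then $\mg(H)\gtrsim S_j$. If $M\in\cH_j$, then $|M|\lesssim S_j$ and $\mg(M)\gtrsim S_{j-1}$, and there are $w_l=O(1)$ such that
\begin{equation}\label{eq:blocks}
M_{l,l}=S_l\big(E+Q(w_l)+o(1)\big),\qquad j-r<l<j.
\end{equation}
\end{lemma}

\begin{proof}
For $H\in\cB_j$, Lemma~\ref{lem:step} gives $H_{j,j}=S_j(E+Q(\xi_1)+o(1))$ with $\xi\in B$. The matrix $E+Q(\xi_1)$ is traceless and bounded away from zero, so $\mg(H_{j,j})\gtrsim S_j$.

Now let $M=X_j(H)$ with $H\in\cB_{j-1}$. The bound on $|M|$ follows from~\eqref{eq:transfer}, \eqref{eq:form}, and~\eqref{eq:X}. For $l=j-s$ with $1\le s<r$, the block $(M-H)_{l,l}$ is $O(\lambda^{-2s}S_j)=O(\lambda^{-\gamma s}S_l)$. This gives~\eqref{eq:blocks}, and also $\mg(M_{j-1,j-1})\gtrsim S_{j-1}$ by the first part.
\end{proof}

We first compare two Hessians of the same generation. This is where the lower bound on $\gamma$ is used.

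\begin{lemma}[chords]\label{lem:chords}
Let $H,H'\in\cA^0_{j-1}$, let $t$ be admissible, and let $D:=[H-tH']_j$. Then
\begin{equation}\label{eq:chord}
\big|[X_j(H)-tX_j(H')]_j-D\big|\le o(1)|D|,
\end{equation}
and consequently
\begin{equation}\label{eq:chordmargin}
\mg(X_j(H)-tX_j(H'))\gtrsim\lambda^{-2r}|X_j(H)-tX_j(H')|.
\end{equation}
If $t=1$, both estimates hold for all $H,H'\in\cA_{j-1}$.
\end{lemma}

\begin{proof}
By~\eqref{eq:form}, all diagonal blocks of $D$ are traceless, and
\begin{align*}
D_{s,s}&=\lambda^{\gamma s}\big((1-t)\tau E+Q(w_{j-s}-tw'_{j-s})\big),\qquad1\le s<r,\\
D_{1,2}&=\lambda^{\gamma}\big((1-t)\tau G+R(z_{j-1}-tz'_{j-1})\big).
\end{align*}
We use the injectivity of $Q$ and $R$ and, if $t\ne1$, also~\eqref{eq:indep} and the bound on the coordinates. This yields
\begin{equation}\label{eq:read}
|1-t|+|w_{j-s}-w'_{j-s}|\lesssim\lambda^{-\gamma s}|D_{s,s}|,\qquad|z_{j-1}-z'_{j-1}|\lesssim\lambda^{-\gamma}|D|.
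\end{equation}
By~\eqref{eq:Xi} and~\eqref{eq:gamma},
\[
|1-t|+|\Xi_j(H)-\Xi_j(H')|\lesssim\big(\lambda^{-\gamma}+\lambda^{r-\gamma(r-1)}\big)|D|=o(1)|D|.
\]
Since $\nabla^2\Psi$ and $\nabla^3\Psi$ are $O(1)$, this proves~\eqref{eq:chord}. As $D$ is traceless, $\mg(D)\gtrsim|D|$, and~\eqref{eq:chordmargin} follows from~\eqref{eq:transfer}.
\end{proof}

We next compare different generations, using the extremality of the plateau.

\begin{lemma}[separation]\label{lem:separation}
Let $M\in\cH_j$ and $M'\in\cH_i$ with $i>j$, and let $t$ be admissible. Then either $M'\in X_j(\cA^0_{j-1})$, or $\mg(M-tM')\gtrsim\lambda^{-2r}S_i$.
\end{lemma}

\begin{proof}
If $i\ge j+2$, then $\mg(M')\gtrsim S_{i-1}$ and $|M|\le o(1)S_{i-1}$ by Lemma~\ref{lem:size}, so the second alternative holds.

Let $i=j+1$. We may write $M=X_j(H)$, $M'=X_{j+1}(H'')$, and $H''=X_j(H')$, where $H,H'\in\cA^0_{j-1}$ and $\xi:=\Xi_j(H')-n'\in B$ for some $n'\in\cN$. If $\Xi_{j+1}(H'')\notin U+\cN$, then $M'=H''$ and the first alternative holds. Otherwise, $Y_j(H'')\in\rho U$ by~\eqref{eq:lattice}, and therefore $\xi\in2\rho U$ by Lemma~\ref{lem:step}.

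Choose $n\in\cN$ with $\Xi_j(H)\in U+n$ if there is one, and $n=0$ otherwise. Let $\eta:=\Xi_j(H)-n$. Then $\nabla^2\Psi(\Xi_j(H))=\nabla^2\psi(\eta)$ and $\eta\notin B$, so that $|\eta-\xi|\ge\rho^r$.

We denote by a hat the principal submatrix with block indices $0,\dots,r-2$. For such indices $s,s'$,
\[
([M'-H'']_j)_{s,s'}=\lambda^{-\gamma}([M'-H'']_{j+1})_{s+1,s'+1}=O(\lambda^{-\gamma}).
\]
With $D:=[H-tH']_j$ and $W:=[M-tM']_j$, we deduce that
\begin{equation}\label{eq:W}
\widehat W=\widehat D+\kappa\big(\widehat{\nabla^2\psi}(\eta)-\widehat{\nabla^2\psi}(\xi)\big)+O(|1-t|)+o(1).
\end{equation}
The diagonal blocks of $D$ are traceless. By~\eqref{eq:form} with $i=j-r$, and by~\eqref{eq:Xi} and~\eqref{eq:read},
\begin{equation}\label{eq:D}
|D_{0,0}|+|D_{0,1}|\lesssim\theta=o(1),\qquad|D_{s,s}|\gtrsim|\eta_{s+1}-\xi_{s+1}|\quad\text{for }1\le s\le r-2.
\end{equation}
We distinguish two cases, according to a small constant $\varepsilon_0>0$.

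\emph{Case $\dist(\eta,B)\le\varepsilon_0$.} The matrix
\[
W_0:=\widehat D+\kappa\big(\widehat{\nabla^2p}(\eta)-\widehat{\nabla^2p}(\xi)\big)
\]
is traceless. Its block $(0,0)$ is $\kappa Q(\eta_1-\xi_1)+o(1)$, its block $(0,1)$ is $\kappa R(\eta_0-\xi_0)+o(1)$, and its other diagonal blocks are the $D_{s,s}$. By~\eqref{eq:D}, $|W_0|\gtrsim|\eta-\xi|-o(1)$. Hence $\mg(W_0)\ge c_1$, where $c_1>0$ is independent of $\varepsilon_0$, $t_0$, and $\lambda$. Since $\nabla^2\psi=\nabla^2p$ on $B$, one has $\widehat W=W_0+O(\varepsilon_0+|1-t|)+o(1)$. We fix $\varepsilon_0$ so small that $\mg(\widehat W)\ge c_1/2-O(|1-t|)-o(1)$.

\emph{Case $\dist(\eta,B)>\varepsilon_0$.} Since $\psi$ has compact support, Assumption~\ref{as:extremal} provides $c_2>0$, depending on $\varepsilon_0$, such that
\[
A^+:(\nabla^2\psi(\eta)-\nabla^2\psi(\xi))\le-c_2,\qquad A^-:(\nabla^2\psi(\eta)-\nabla^2\psi(\xi))\ge c_2.
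\]
The matrices $A^\pm$ involve only the indices $0,1$, and $1\le r-2$. Moreover $A^\pm:D=o(1)$, by~\eqref{eq:D} and because $D_{1,1}$ is traceless. As $A^\pm\ge0$, it follows from~\eqref{eq:W} that $\mg(\widehat W)\ge c_3-O(|1-t|)-o(1)$, where $c_3>0$ is independent of $t_0$ and $\lambda$.

We now fix $t_0$ close enough to one. In both cases $\mg(W)\ge\mg(\widehat W)\gtrsim1$ for large $\lambda$, and we conclude by~\eqref{eq:transfer}.
\end{proof}

\begin{theorem}[ellipticity]\label{thm:elliptic}
For all $M,M'\in\bigcup_{j\in\ZZ}\cH_j$ and all admissible $t$,
\begin{equation}\label{eq:elliptic}
\mg(M-tM')\gtrsim\lambda^{-2r}|M-tM'|.
\end{equation}
In particular, there is a uniformly elliptic operator that vanishes on $\cH$. For every such operator $F$, the function $u$ is a viscosity solution of $F(\nabla^2u)=0$ in $\Omega_0$.
\end{theorem}

\begin{proof}
Since $1/t$ is also admissible, we may assume that $M\in\cH_j$ and $M'\in\cH_i$ with $i\ge j$. If $M'\in X_j(\cA^0_{j-1})$, which is the case when $i=j$, we apply Lemma~\ref{lem:chords}. Otherwise we apply Lemma~\ref{lem:separation} and the bound $|M-tM'|\lesssim S_i$. This proves~\eqref{eq:elliptic}, and Proposition~\ref{prop:fit} provides the operator.

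Assume that $u-\varphi$ has a strict local maximum at $y\in\Omega_0$. Then $u_j-\varphi$ has local maxima at points $y_j\to y$, where $\nabla^2u_j(y_j)\le\nabla^2\varphi(y_j)$. On $C_j$, the largest eigenvalue of $\nabla^2u_j$ is $\gtrsim S_j$ by Lemma~\ref{lem:size}. Therefore $y_j\notin C_j$ for large $j$, so that $\nabla^2u_j(y_j)=\nabla^2u(y_j)\in\cH$. It follows that $F(\nabla^2\varphi(y_j))\ge0$, and we pass to the limit. Minima are treated in the same way.
\end{proof}

Let us define $\varepsilon_\lambda$ by $\#\cN=\lambda^{d-\varepsilon_\lambda}$. The volume of a cell is divided by $\lambda^d$ at each generation, so $C_{j+1}$ fills the fraction $\lambda^{-\varepsilon_\lambda}<1$ of each cell of $C_j$. By~\eqref{eq:lattice},
\begin{equation}\label{eq:eps}
0<\varepsilon_\lambda\lesssim1/\log\lambda.
\end{equation}

\begin{theorem}[irregularity]\label{thm:irregular}
The set $\Sigma$ is a null set of Hausdorff dimension at least $d-\varepsilon_\lambda$. If $(2-\gamma)\delta>\varepsilon_\lambda$, then $\int_{\omega\setminus\Sigma}|\nabla^2u|^\delta\,dx=\infty$ for every open set $\omega$ that meets $\Sigma$.
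\end{theorem}

\begin{proof}
In this proof, $c$ and $C$ may depend on $\lambda$ and $\omega$, but not on $j$. One has $|C_j|=\lambda^{-\varepsilon_\lambda j}|C_0|\to0$. The set $\omega$ contains a cell, so $|\omega\cap(C_j\setminus C_{j+1})|\ge c\lambda^{-\varepsilon_\lambda j}$ for large $j$. On this set $\nabla^2u\in\cH_{j+1}$, hence $|\nabla^2u|\gtrsim S_j$ by Lemma~\ref{lem:size}. The integral is thus at least $c\lambda^{((2-\gamma)\delta-\varepsilon_\lambda)j}$ for all large $j$.

Consider the probability measure on $\Sigma$ that gives equal mass to all cells of each generation. The cells of $C_j$ are disjoint, with diameter at most $C\lambda^{-j}$ and volume at least $c\lambda^{-dj}$. A ball of radius $\lambda^{-j}$ therefore meets at most $C$ of them, and has mass at most $C\lambda^{-(d-\varepsilon_\lambda)j}$. The mass distribution principle gives the bound on the dimension.
\end{proof}

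\section{Variants of the operator}\label{sec:variants}

The operator $F_0$ of Proposition~\ref{prop:fit} is only Lipschitz continuous, and need not have the form~\eqref{eq:isaacs}. By Theorem~\ref{thm:elliptic}, it may be replaced by any uniformly elliptic operator vanishing on $\cH$. We give two such replacements. The notation $\mu$, $\cE$, $\cP$ is that of Proposition~\ref{prop:fit}, with $c\simeq\lambda^{-2r}$ small enough.

\subsection{A smooth operator}

\begin{proposition}[smooth case]\label{prop:smooth}
There is a uniformly elliptic $F\in C^\infty(\cS_d)$ that vanishes on $\cH$ and has bounded derivatives of each positive order.
\end{proposition}

\begin{proof}
Here $\lambda$ is fixed, and ``uniform'' means independent of $j\ge1$ and of the base point in $\cH$.

\emph{Local structure.} By Lemma~\ref{lem:separation} with $t=1$, there is a uniform $r_0>0$ with the following property. If a ball of radius $r_0$ meets $\cH$, and $j\ge1$ is the least index such that it meets $\cH_j$, then its intersection with $\cH$ lies in $X_j(\cA_{j-1})$. By~\eqref{eq:chord}, the maps $X_j$ are uniformly bi-Lipschitz. By~\eqref{eq:selfsimilar} and $S_r>1$, their derivatives of each positive order are uniformly bounded.

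Let $M\in\cH$, and let $V$ be the tangent space at $M$ to the manifold $X_j(\cA_{j-1})$ associated with the ball centered at $M$. We apply the inverse function theorem and reduce $r_0$. In this ball, the manifold is then contained in a graph $\{M+T+f(T)\}$ over a ball of $V$, where $f$ takes values in $V^\perp$, has uniformly bounded derivatives, and satisfies $Df(0)=0$.

By~\eqref{eq:chordmargin} and~\eqref{eq:pucci}, $\cP\ge0$ on $V$. The Hahn--Banach theorem gives a linear form below $\cP$ that vanishes on $V$, that is, a matrix $A\in\cE\cap V^\perp$. For $T\in V$ and $T'\in V^\perp$, let
\[
F_M(M+T+T'):=A:(T'-f(T)).
\]
This function vanishes on $\cH$ in the ball, and $DF_M(M)=A$. After reducing $r_0$ again, $\frac12I\le DF_M\le2\mu I$ in the ball.

\emph{Gluing near $\cH$.} Let $\varrho:=\dist(\cdot,\cH)$. The balls of radius $r_0$ centered at a maximal $r_0/4$-separated subset of $\cH$ have bounded overlap. They carry a partition of unity on $\{\varrho<r_0/4\}$ with uniformly bounded derivatives. We use it to glue the $F_M$ into a function $F_1$. All the $F_M$ vanish on $\cH$, so on this set $F_1=0$ and $DF_1$ is a convex combination of the $DF_M$. Since $D^2F_1$ is bounded, there is $r_1>0$ such that $\frac13I\le DF_1\le3\mu I$ on $\{\varrho<r_1\}$.

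\emph{Extension.} Given $\varepsilon>0$, let $r_2:=\frac12r_1e^{-1/\varepsilon}$. Let $F_2$ and $\zeta$ be the mollifications, at scale $r_2/2$, of
\[
F_0\qquad\text{and}\qquad\min\big\{1,\max\{0,\varepsilon\log(r_1/(2\varrho))\}\big\}.
\]
Then $DF_2\in\cE$ and $|D\zeta|\le2\varepsilon/\varrho$. Moreover, $\zeta=1$ where $\varrho\le r_2/2$, and $\zeta=0$ where $\varrho\ge3r_1/4$. Since $F_0$ and $F_1$ vanish on $\cH$, one has $|F_1-F_2|\le C\varrho$ on the support of $D\zeta$, with $C$ independent of $\varepsilon$. The function $F:=\zeta F_1+(1-\zeta)F_2$ vanishes on $\cH$, and
\[
|DF-\zeta DF_1-(1-\zeta)DF_2|\le2C\varepsilon.
\]
For small $\varepsilon$, it has all the required properties.
\end{proof}

\subsection{An Isaacs operator}\label{subsec:isaacs}

The operator in~\eqref{eq:isaacs} is positively homogeneous, so it must vanish on the whole cone generated by $\cH$.

\begin{lemma}[ellipticity, homogeneous case]\label{lem:cone}
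If~\eqref{eq:indep} holds, then~\eqref{eq:elliptic} holds for all $t\ge0$.
\end{lemma}

\begin{proof}
By continuity, we may assume $t>0$. Let $M\in\cH_j$ and $M'\in\cH_i$. Since $r\ge3$, there is $l$ with $j-r<l<j$ and $l\not\equiv i$ modulo $r$. By~\eqref{eq:selfsimilar}, we may move a power of $S_r$ between $t$ and $M'$ so that also $i-r<l<i$. If $t$ is now admissible, Theorem~\ref{thm:elliptic} applies. Otherwise $|1-t|\gtrsim1+t$, and by~\eqref{eq:blocks},
\[
(M-tM')_{l,l}=S_l\big((1-t)E+Q(w_l-tw_l')+(1+t)\,o(1)\big).
\]
The sum of the first two terms in the parentheses is traceless, and has norm $\gtrsim|1-t|$ by~\eqref{eq:indep}. Hence $\mg(M-tM')\gtrsim(1+t)S_l$. On the other hand, $|M-tM'|\lesssim(1+t)S_{l+r}\le(1+t)\lambda^{2r}S_l$.
\end{proof}

\begin{proposition}[Isaacs case]\label{prop:isaacs}
If~\eqref{eq:indep} holds, then an operator of the form~\eqref{eq:isaacs} vanishes on $\cH$.
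\end{proposition}

\begin{proof}
Let $\Lambda_1$ be the closure of $\{M/|M|\mid M\in\cH\}$, and let $\Lambda_2:=\cE$. For $\alpha\in\Lambda_1$, set $\cE_\alpha:=\{A\in\cE\mid A:\alpha\le0\}$. By Lemma~\ref{lem:cone} with $t=0$ and by~\eqref{eq:pucci}, $\min_{A\in\cE}A:\alpha=-\cP(-\alpha)\le-d$. The compact convex set $\cE_\alpha$ is therefore nonempty and depends continuously on $\alpha$. We let $A^{\alpha,\beta}$ be the nearest point to $\beta$ in $\cE_\alpha$, which is continuous in $(\alpha,\beta)$.

For $M\in\cH$, the minimax theorem, Lemma~\ref{lem:cone}, and~\eqref{eq:pucci} give
\[
\max_{\beta\in\Lambda_2}A^{\alpha,\beta}:M=\max_{A\in\cE}\,\inf_{t\ge0}A:(M-t\alpha)=\inf_{t\ge0}\cP(M-t\alpha)\ge0.
\]
Equality holds for $\alpha=M/|M|$.
\end{proof}

\section{Realization of the framework}\label{sec:realization}

\subsection{Profiles}

The extremality of the plateau will come from the following function of two groups of variables.

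\begin{lemma}[saddle plateau]\label{lem:saddle}
Let $n\ge1$, and denote by $\Delta_\pm$ the Laplacians in $y^\pm\in\RR^n$. There is $v\in C_c^\infty(\RR^{2n})$ that equals $\frac12(|y^+|^2-|y^-|^2)$ on $\{|y^+|\le1,\ |y^-|\le1\}$, and satisfies $\Delta_+v<n$ and $\Delta_-v>-n$ everywhere else.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, equal to one exactly on $(-\infty,1]$, and zero on $[2,\infty)$. Let $\zeta$ be smooth and nonincreasing, with $\zeta(s)=1-s$ for $s\le1/2$ and $\zeta(s)=0$ for $s\ge1$. For $y\in\RR^n$ and small $\varepsilon>0$, define
\[
g(y):=-\int_{|y|}^\infty s\chi(s)\,ds,\qquad f(y):=\int_0^{|y|}s(1-\chi(s))\,ds,\qquad a:=\zeta(\varepsilon f).
\]
The function $g$ is nonpositive, vanishes for $|y|\ge2$, and equals $|y|^2/2+g(0)$ for $|y|\le1$. One has $\Delta g=n\chi+|y|\chi'\le n$, with equality exactly for $|y|\le1$. The function $a$ has compact support and values in $[0,1]$, and equals one exactly for $|y|\le1$. For $|y|\le2$, one has $\Delta a=-\varepsilon(n-\Delta g)\le0$. Finally $\Delta a=O(\varepsilon)$, because $\Delta f$ is bounded and $|\nabla f|^2\le|y|^2=O(1/\varepsilon)$ on the support of $a$.

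Let $v:=g(y^+)a(y^-)-a(y^+)g(y^-)$, which has the stated form when $|y^+|,|y^-|\le1$. One has
\[
\Delta_+v=\Delta g(y^+)\,a(y^-)-\Delta a(y^+)\,g(y^-).
\]
If $|y^+|\ge2$, this is $O(\varepsilon)$, hence less than $n$. If $|y^+|\le2$, it is at most $\Delta g(y^+)a(y^-)$, which is less than $n$ unless $|y^+|,|y^-|\le1$. The bound on $\Delta_-v$ follows by antisymmetry.
\end{proof}

\begin{proposition}[existence of profiles]\label{prop:profile}
For $k\in\{2,3\}$ and $r\ge3$, there is a profile satisfying Assumptions~\ref{as:plateau}--\ref{as:boxes}. If $k=3$, it also satisfies~\eqref{eq:indep}.
\end{proposition}

\begin{proof}
We choose linear coordinates $(y^+,y^-,y')$ on $\RR^d$ and a polynomial $P$ as follows.

\emph{Case $k=2$.} We identify $\RR^2$ with $\mathbb C$, and let $n:=2$, $y^\pm:=\xi_0\pm\xi_1$, $y':=(\xi_2,\dots,\xi_{r-1})$, and $P:=\re((2+\xi_1)\xi_0^2)$.

\emph{Case $k=3$.} We write $\xi_0=(a_1,a_2,a_3)$ and $\xi_1=(b_1,b_2,b_3)$. We let $n:=1$, $y^+:=a_1$, $y^-:=a_2$, and $P:=b_1a_2a_3+b_2a_1a_3+b_3a_1a_2$. The vector $y'$ gathers all other components of $\xi$.

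In both cases $\Delta_\pm P=0$. Moreover $\Delta_\pm=A^\pm:\nabla^2$, with $A^\pm$ of the form required in Assumption~\ref{as:extremal}: its block $(1,1)$ is $I/4$ if $k=2$, and zero if $k=3$. Let $B:=\{|y^+|,|y^-|,|y'|\le1\}$, let $\zeta\in C_c^\infty(\RR^d)$ equal one on an open neighborhood $V$ of $B$, and set
\[
\psi:=\chi(|y'|)\,v(y^+,y^-)+\varepsilon\zeta P,
\]
with $\chi$ and $v$ as above. For $\varepsilon=0$, one has $\pm\Delta_\pm\psi\le n$, with equality exactly on $B$. The term $\varepsilon\zeta P$ does not change $\Delta_\pm\psi$ in $V$, and outside $V$ the inequalities hold with a positive gap. Hence Assumption~\ref{as:extremal} holds for small $\varepsilon>0$.

On $B$, one has $\psi=2\xi_0\cdot\xi_1+\varepsilon P$ if $k=2$, and $\psi=\frac12(a_1^2-a_2^2)+\varepsilon P$ if $k=3$. In the first case, $Q(w)$ is the Hessian of $\xi_0\mapsto\varepsilon\re(w\xi_0^2)$, and $E+Q(\xi_1)=Q(2+\xi_1)\ne0$ since $|\xi_1|\le1$ on $B$. In the second case, $E=\operatorname{diag}(1,-1,0)$, and $Q$ is an isomorphism onto the symmetric matrices with zero diagonal, which gives~\eqref{eq:indep}. In both cases the matrices $Q(w)$ have no common kernel, so $R$ is injective. This proves Assumption~\ref{as:plateau}.

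Finally, choose $c,C>0$ such that $\{|\xi|_\infty\le c\}\subset B$ and $\supp\psi\subset\{|\xi|_\infty<C\}$, and let $\rho:=c/(3C)$. Replacing $\psi$ by $\xi\mapsto\psi((C\rho^{-s}\xi_s)_s)$ gives Assumption~\ref{as:boxes}. The other properties are preserved, since each block is multiplied by a scalar.
\end{proof}

\subsection{Order of convergence}

The oscillations of $u$ occupy so much volume that no shape-regular mesh can isolate them cheaply.

\begin{theorem}[order barrier]\label{thm:barrier}
For all $m\in\mathbb N$ and $\sigma>0$, there is $c>0$ such that every piecewise polynomial $v$ of degree at most $m$, on any $\sigma$-regular mesh of $\Omega_0$ with $N$ elements, satisfies
\[
\|u-v\|_{L^1(\Omega_0)}\ge c\,h^{(\gamma+\varepsilon_\lambda)/(1-\varepsilon_\lambda)},\qquad h:=N^{-1/d}.
\]
\end{theorem}

\begin{proof}
The constants $c$, $C$ may depend on $\lambda$, $m$, and $\sigma$. Let an element $K$ be star-shaped with respect to a ball of center $x_K$ and radius $r_K=\sigma\diam K$. For $\ell<r_K$, the set $x_K+(1-\ell/r_K)(K-x_K)$ lies at distance at least $\ell$ from $\partial K$. Hence, for every $\ell>0$, the points of $K$ within distance $\ell$ of $\partial K$ have volume at most $d\ell|K|/r_K\le C\ell|K|^{1-1/d}$. By H\"older's inequality, the $\ell$-neighborhood in $\Omega_0$ of the mesh skeleton has volume at most $C\ell/h$.

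The boxes of generation $j$ are disjoint and congruent, with diameter at most $C\lambda^{-j}$ and total volume at least $c\lambda^{-\varepsilon_\lambda j}$. Those that meet the skeleton have total volume at most $C\lambda^{-j}/h$. We may therefore choose $j\ge1$ with $\lambda^{-(1-\varepsilon_\lambda)j}\ge ch$ such that at least half of the boxes are each contained in a single element.

For such a box, consider the subset $a+L_j^{-1}(U\setminus B)$. There, by~\eqref{eq:uj}, $u-v$ is the sum of $\kappa\lambda^{-\gamma j}\psi(L_j(\cdot-a))$ and a polynomial of degree at most $\max\{m,3\}$. The function $\psi$ vanishes near $\partial U$ but not identically on $U\setminus B$, because $A^+:\nabla^2\psi>0$ on $\partial B$. It thus has positive distance in $L^1(U\setminus B)$ from these polynomials. Summing over the boxes gives $\|u-v\|_{L^1(\Omega_0)}\ge c\lambda^{-(\gamma+\varepsilon_\lambda)j}$, and the result follows.
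\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the profile of Proposition~\ref{prop:profile}, and $\gamma<\frac r{r-1}+\delta$ satisfying~\eqref{eq:gamma}. By~\eqref{eq:eps}, we may fix $\lambda$ so large that all the preceding results apply and
\[
\varepsilon_\lambda<(2-\gamma)\delta,\qquad\frac{\gamma+\varepsilon_\lambda}{1-\varepsilon_\lambda}\le\frac r{r-1}+\delta.
\]
By Theorem~\ref{thm:elliptic}, $u$ is a viscosity solution in $\Omega_0$ for the operator of Proposition~\ref{prop:smooth} and, if $k=3$, for that of Proposition~\ref{prop:isaacs}. Theorem~\ref{thm:irregular} gives (i) and (ii), and Theorem~\ref{thm:barrier} gives (iii). A diagonal linear change of variables maps the box $\Omega_0$ onto $\Omega$. It preserves all these statements, up to the values of $\mu$, $\sigma$, and $c$.
\end{proof}

\end{document}
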